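\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[hcentering, hscale=0.72, vscale=0.78]{geometry}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{step}{Step}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notat}{Notation}

\newlist{enumthm}{enumerate}{1}
\setlist[enumthm,1]{label=\textup{(\roman*)}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\erz}[1]{\langle #1 \rangle}
\newcommand{\nteq}{\trianglelefteq}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Z}{\mathbf{Z}}
\DeclareMathOperator{\C}{\mathbf{C}}
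\DeclareMathOperator{\N}{\mathbf{N}}
\DeclareMathOperator{\syl}{Syl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Solvability of Groups with Anticentral Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Ladisch proved that a finite group $G$ is solvable if some element
  has a centralizer of order $\abs{G:G'}$. We deduce this from the
  classification of finite simple groups in one page, by computing a
  determinant and a sign. We then show that the classification can be
  avoided: a second, longer proof rests on the odd order theorem, the
  local $C(G,T)$ theorem and Goldschmidt's theorem on strongly closed
  abelian subgroups.
\end{abstract}
\maketitle

\section{Definition}
All groups considered are finite. The conjugacy class of an element
$a$ of a group $G$ is a subset of $aG'$, and therefore
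\begin{equation}\label{bound}
  \abs{\C_G(a)}\geq\abs{G:G'}.
\end{equation}
\begin{defi}
  Following Ladisch~\cite{lad}, we call $a$ \emph{anticentral} if
  equality holds in~\eqref{bound}, that is, if $a^G=aG'$.
  By a \emph{supplement} in $G$ we mean a subgroup $H$ with $HG'=G$.
\end{defi}
The condition $a^G=aG'$ is inherited by factor groups. Our subject is
the theorem that it forces $G$ to be solvable~\cite[Theorem~4.3]{lad}.
Sections~\ref{sec:supp} and~\ref{sec:solv} contain the short proof and
are complete in themselves. The remaining sections serve only to
remove the classification of finite simple groups.

\section{Supplements}\label{sec:supp}
The following is part of~\cite[Proposition~3.1]{lad}. We prove it
directly.
\begin{lem}\label{supp}
  Let $a$ be anticentral in $G$ and let $H$ be a supplement. Then
  $H'=H\cap G'$, and $H$ contains a conjugate $b$ of $a$ which is
  anticentral in $H$ and satisfies $\C_G(b)\leq H$.
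\end{lem}
\begin{proof}
  Choose $b\in H\cap aG'$. By~\eqref{bound}, applied to $H$,
  \[ \abs{H:H'}\leq\abs{\C_H(b)}\leq\abs{\C_G(b)}=\abs{G:G'}
     =\abs{H:H\cap G'}\leq\abs{H:H'}. \qedhere\]
\end{proof}
\begin{prop}\label{simple}
  Suppose that $G$ has an anticentral element and a minimal normal
  subgroup $N=S_1\times\dots\times S_m$, with $S_i\cong S$ nonabelian
  simple. Let $p$ be a prime dividing $\abs{S}$.
  \begin{enumthm}
  \item\label{det} The Sylow $p$-subgroups of $S$ are not cyclic.
  \item\label{sign} The set of ordered pairs of Sylow $p$-subgroups of
    $S$ with trivial intersection is not an orbit of $S$.
  \end{enumthm}
\end{prop}
\begin{proof}
  Since $N\leq G'$, Lemma~\ref{supp} shows that
  \begin{equation}\label{key}
    H\cap N\leq H' \quad\text{whenever } HN=G.
  \end{equation}

  \ref{det} Suppose that $P_i\in\syl_p(S_i)$ is cyclic. Put
  $P=P_1\times\dots\times P_m$ and $H=\N_G(P)$, so that $HN=G$ by the
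  Frattini argument. By Burnside's transfer theorem, some
  $x\in\N_{S_1}(P_1)$ induces a nontrivial $p'$-automorphism on $P_1$.
  On the $H$-module $P/\Phi(P)\cong\mathbb{F}_p^m$, this element acts as
  $\operatorname{diag}(\lambda,1,\dots,1)$ with $\lambda\neq1$. Its
  determinant is not $1$, so $x\notin H'$, contrary to~\eqref{key}.

  \ref{sign} Otherwise the pairs $(P,Q)$ of Sylow $p$-subgroups of $N$
  with $P\cap Q=1$ form an orbit of $N$. Let $H$ be the stabilizer in
  $G$ of one such set $\{P,Q\}$. Then $HN=G$, and some $x\in N$ sends
  $(P,Q)$ to $(Q,P)$. Now $x\in H$ is an odd permutation of $\{P,Q\}$,
  so $x\notin H'$, contrary to~\eqref{key}.
\end{proof}
For $m=1$, part~\ref{det} is contained in~\cite[Proposition~3.6]{lad},
which extends a lemma of Gross~\cite[Lemma~3]{row}. The determinant is
what allows $m>1$. Part~\ref{sign} is an elementary form of Rowley's
idea of exchanging opposite chambers of a building~\cite{row}, which is
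also used in~\cite{lad}.

\section{Solvability}\label{sec:solv}
\begin{thm}[Ladisch]\label{main}
  If $G$ has an anticentral element, then $G$ is solvable.
\end{thm}
\begin{proof}
  If not, a factor group of $G$ has a nonabelian minimal normal
  subgroup, and Proposition~\ref{simple} applies. By the
  classification, $S$ is alternating, sporadic, the Tits group, or of
  Lie type.

  In the first three cases some prime divides $\abs{S}$ exactly once:
  for $A_n$ take a prime $p$ with $n/2<p\leq n$, and for the other
  groups take the largest prime divisor of the order. This
  contradicts~\ref{simple}\ref{det}.

  Let $S$ be of Lie type in characteristic $p$, and let
  $U\in\syl_p(S)$. By the Bruhat decomposition, each pair of Sylow
  $p$-subgroups is conjugate to $(U,U^w)$ for some $w$ in the Weyl
  group, and $U\cap U^w=1$ if and only if $w$ is the longest
  element~\cite[\S2.5]{car}. This contradicts~\ref{simple}\ref{sign}.
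\end{proof}
We have used nothing about automorphisms, conjugacy classes or
characters of simple groups. The proof in~\cite{lad} goes through
nilpotent supplements and then needs the automorphisms of $A_n$, the
classes of the sporadic groups and the apartments of the building of
$N$. Another known route is to extend a nonprincipal irreducible
character of $N$ to $G$, as in~\cite{bel}. This requires the
extendibility of Steinberg characters, character tables and tensor
induction~\cite{bclp}.

In fact every nonabelian simple group has a nontrivial cyclic Sylow
subgroup~\cite{klst}. A reader willing to quote this needs only
\ref{simple}\ref{det}, with no distinction of cases.
\begin{remark}
  Guralnick and Navarro~\cite[Theorem~B(a)]{gn} showed more generally,
  again by the classification, that $N\nteq G$ is solvable if
  $aN\subseteq a^G$. The proof above gives this too. The hypothesis
  passes to chief factors below $N$, so we need only
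  check~\eqref{key}, and may assume $a\in H$. As $a^G$ is a union of
  cosets of $N$, we have $\abs{\C_G(a)}=\abs{\C_{G/N}(aN)}$. The group
  $\{h\in H\mid[a,h]\in N\}$ thus has order
  $\abs{H\cap N}\abs{\C_G(a)}$. Hence it is transitive on
  $a(H\cap N)$, and $H\cap N\leq H'$.
\end{remark}

\section{Solvable groups}
We now prepare the proof without the classification. It takes only
Lemma~\ref{supp} from the preceding sections. Standard facts on
coprime action are used freely~\cite[Chapter~8]{ks}.
\begin{notat}
  We write $O(H)$ for the largest normal subgroup of odd order of $H$.
  For a $2$-group $P$, let $\Omega\Z(P)=\{z\in\Z(P)\mid z^2=1\}$. Let
  $\cA(P)$ be the set of elementary abelian subgroups of largest
  order, $2^{d(P)}$ this order, and $J(P)=\erz{\cA(P)}$.
\end{notat}
If $V,B\leq P$ are elementary abelian, then so is $V\C_B(V)$, and its
order is at least $\abs{V:\C_V(B)}\abs{\C_B(V)}$. For $B\in\cA(P)$ we
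get
\begin{equation}\label{off}
  \abs{V:\C_V(B)}\leq\abs{B:\C_B(V)},
  \quad\text{and equality implies } V\leq J(P).
\end{equation}
In particular, $\Omega\Z(P)\leq J(P)$.

\begin{lem}\label{module}
  Let $H$ be solvable with an anticentral element $a$, let $V$ be a
  minimal normal subgroup of even order, and put $\bar H=H/\C_H(V)$.
  \begin{enumthm}
  \item\label{singer} If $1\neq h\in\bar H'$ has odd order, then
    $\erz{h}$ is not transitive on $[V,h]\setminus\{1\}$.
  \item\label{inv} Every involution $t\in\bar H'$ satisfies
    $\abs{[V,t]}\geq8$.
  \item\label{large} If $P$ is a $2$-group with $V\leq P\leq H'$, then
    $V$ centralizes all elementary abelian subgroups of $P$ of order at
    least $2^{d(P)-1}$. In particular, $V\leq\Z(J(P))$.
  \end{enumthm}
\end{lem}
\begin{proof}
  We may assume $\bar H\neq1$. Note that $O_2(\bar H)=1$. Let
  $F/\C_H(V)$ be a minimal normal subgroup of $\bar H$. It is an
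  $r$-group with $r$ odd; let $R\in\syl_r(F)$. Then
  $\N_V(R)=\C_V(F)=1$, and $\N_H(R)$ is a supplement by the Frattini
  argument for $RF'\nteq H$. By Lemma~\ref{supp}, no element of
  $a^H=aH'$ has a nontrivial fixed point on $V$
  (compare~\cite[Proposition~4.1]{lad}). From this we deduce:
  \begin{itemize}
  \item[$(*)$] Let $r$ be an odd prime and $1\neq X\leq\bar H'$ an
    $r$-group which is irreducible on $Y=[V,X]$. Let $C$ be the
    centralizer of $\C_V(X)$ in $\bar H'$. If $1\neq y\in Y$, then the
    orbit of $y$ under $\N_{\bar H}(Y)$ is not contained in $y^C$.
  \end{itemize}
  By the Frattini argument, some $b\in\bar a\bar H'$ normalizes a Sylow
  $r$-subgroup of $\bar H'$ containing $X$. Put $Y_j=Y^{b^j}$, and let
  $k\geq1$ be least with $Y_k=Y$. For $0<j<k$, the $r$-group
  $X_j=\erz{X,X^{b^j}}$ satisfies $[V,X_j]=YY_j$. Some irreducible
  summand of this module is not centralized by $X$, and so contains
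  $Y$. The dimension of a nontrivial irreducible $\mathbb{F}_2$-module
  of an $r$-group is a power of $r$ times the order of $2$ modulo $r$.
  As $r>2$, the summand equals $Y$. By symmetry $Y_j$ is also an
  irreducible $X_j$-module, and $[Y_j,X]\leq Y\cap Y_j=1$. If now
  $y^{b^kc}=y$ with $c\in C$, then $bc$ fixes
  $yy^b\cdots y^{b^{k-1}}\neq1$. This is impossible, which
  proves~$(*)$.

  \ref{singer} Otherwise $h$ acts on $Y=[V,h]$ as a generator of
  $\mathbb{F}_{2^n}^{\times}$ acts on $\mathbb{F}_{2^n}$, where
  $n\geq2$. By Zsigmondy's theorem, $2$ has order $n$ modulo some prime
  power (take $9$ if $n=6$). So a Sylow subgroup $X$ of $\erz{h}$ is
  irreducible on $Y$. Then $h\in C$, and $(*)$ is violated.

  \ref{inv} Suppose $\abs{[V,t]}\leq4$. An element $u\neq1$ of odd
  order inverted by $t$ is a product of two conjugates of $t$. So
  $\abs{[V,u]}\leq16$, and $u$, being real in $\GL_4(2)\cong A_8$, has
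  order $3$ or $5$. By~\ref{singer}, $\abs{[V,u]}=16$.

  For some odd prime $r$, the involution $t$ acts nontrivially on
  $R/\Phi(R)$, where $R=O_r(\bar H)$. Its determinant is $1$, so its
  $(-1)$-eigenspace has dimension at least $2$. Choose two commutators
  $[g_1,t]$, $[g_2,t]$ with $g_i\in R$ which are independent modulo
  $\Phi(R)$. They are inverted by $t$ and generate a noncyclic group
  $X\leq\erz{t,t^{g_1},t^{g_2}}$. So $Y=[V,X]$ has dimension at most
  $6$, and $r=3$ because $25\nmid\abs{\GL_6(2)}$. If $X$ were abelian,
  the sum of $\dim[V,X_0]$ over its four subgroups $X_0$ of order $3$
  would be both $16$ and $3\dim Y$. So $X$ is nonabelian, hence
  irreducible on $Y$, and $\dim Y=6$.

  The group $\{g\in R\cap\bar H'\mid[V,g]\leq Y\}$ contains $X$ and
  embeds in a Sylow $3$-subgroup $C_3\wr C_3$ of $\GL(Y)$, properly
  by~\ref{singer}. It therefore equals $X$. Thus $\N_{\bar H}(Y)$
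  normalizes $X$, and $X$ has order $27$. Being generated by elements
  of order $3$, it has exponent $3$. Each of its twelve noncentral
  subgroups of order $3$ fixes three nonidentity elements of $Y$, and
  these $36$ elements are distinct. The other $27$ form the only
  regular $X$-orbit on $Y$. This orbit is invariant under
  $\N_{\bar H}(Y)$, contrary to~$(*)$.

  \ref{large} Let $B\leq P$ be elementary abelian with
  $\abs{\bar B}=2^k>1$. Then $\bar B$ acts faithfully on the Fitting
  subgroup of $\bar H$, which has odd order. By Thompson's dihedral
  lemma~\cite[Lemma~5.34]{thoN}, $\bar H$ contains a direct product
  $D_1\times\dots\times D_k$ of dihedral groups of twice odd prime
  order, with $\bar B=\erz{t_1,\dots,t_k}$ and $t_i\in D_i$. By the
  $P\times Q$ lemma, $O(D_i)$ acts nontrivially on
  $\C_V(\erz{t_1,\dots,t_{i-1}})$, and hence so does $t_i$. Using
  \ref{inv} for $t_1$, we get $\abs{V:\C_V(B)}\geq2^{k+2}$. Thus
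  $2^{d(P)}\geq\abs{V\C_B(V)}\geq4\abs{B}$.
\end{proof}

The next proof adapts Thompson's factorization method~\cite{thoF}.
\begin{prop}\label{normal}
  Let $H$ be solvable with an anticentral element. Let $K\nteq H$ with
  $K\leq H'$ and $O(K)=1$, let $T\in\syl_2(K)$ and $J=J(T)$. Let
  $A\leq T$ be elementary abelian and normalized by $\N_H(J)$. Suppose
  that $A$ centralizes all elementary abelian subgroups of $T$ of order
  at least $2^{d(T)-1}$, and that no element of $T$ induces a
  transvection on $A$. Then $A\nteq H$.
\end{prop}
\begin{proof}
  Put $R=O_2(K)$ and $F=O_{2,2'}(K)$, so that $\C_K(R)\leq R$. We may
  assume $T\neq R$. By Lemma~\ref{supp}, the hypotheses pass to any
  subgroup $H_1\geq\N_H(T)$, with $K\cap H_1$ in place of $K$. By
  induction, $H_1$ normalizes $A$ if $H_1<H$. The normalizer of
  $T\cap O_{2,2',2}(K)$ is such a subgroup, and its product with $F$ is
  $H$. We may therefore assume $H=F\N_H(T)$.

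  Then $F_0=[F,J]R$ is normal in $H$. It centralizes $\Z(R)$. Indeed,
  $F_0$ has no nontrivial fixed point on $[\Z(R),F_0]$, whereas by
  \ref{module}\ref{large} every minimal normal subgroup of $H$ in
  $\Z(R)$ is centralized by $J$, and so by $F_0$.

  The group $F/R$ is generated by $\C_{F/R}(J)$ and the groups
  $[\C_{F/R}(B_0),B]$, where $B\in\cA(T)$ and
  $\abs{B:B_0}=2$~\cite[8.3.4]{ks}. The preimage of $\C_{F/R}(J)$
  normalizes $J(JR)=J$, hence $A$. The other groups are generated by
  images of elements $x\in F_0$ of odd order such that
  $[B_0,x]\leq R$ and $x^b=x^{-1}$ for some $b\in B$. It suffices to
  show that $X=\erz{x}$ centralizes $A$.

  As $b$ centralizes $A$ and $bb^x=x^2$, we have
  $\C_A(X)=\C_A(b^x)=A\cap A^x$. Call this group $A_0$; it is
  normalized by $R$. Since $B_0^x\leq B_0R\leq T$, the group $AB_0^x$
  is elementary abelian. So $A\cap B_0^x$, which lies in $A_0$, has
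  index at most $2$ in $A$. It follows that $[A,R]\leq A_0$ and
  $[A,R,X]=1$. Moreover, $[R,X]$ centralizes $A_0$ and induces no
  transvections on $A$, so $[R,X,A]=1$. The three subgroups lemma gives
  $[A,X]\leq\C_K(R)=\Z(R)$. Thus $X$ acts on $A\Z(R)$ and is trivial on
  $\Z(R)$ and on $A\Z(R)/\Z(R)$. Hence $[A,X]=1$.
\end{proof}

\section{Pushing up}
We quote two results of Bundy, Hebbinghaus and Stellmacher~\cite{bhs},
whose proofs do not use the classification. The first is their theorem
on minimal parabolic groups. The second is the case of such groups in
the local $C(G,T)$ theorem, which goes back to Aschbacher.
\begin{thm}\label{cgt}
  Let $L$ be a group, $Q\in\syl_2(L)$, $R=O_2(L)$ and $U=\Omega\Z(R)$.
  Suppose that $\C_L(R)\leq R<Q$ and that $Q$ lies in a unique maximal
  subgroup $L_0$ of $L$.
  \begin{enumthm}
  \item\label{ff} Suppose that neither $\Omega\Z(Q)$ nor $J(Q)$ is
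    normal in $L$. Then $\erz{J(Q)^L}$ induces on $U$ a group
    $E=E_1\times\dots\times E_s$ whose factors are permuted
    transitively by $Q$. We have $U=\C_U(E)[U,E_1]\cdots[U,E_s]$ and
    $[U,E_i,E_j]=1$ for $i\neq j$. Each $E_i$ is $\SL_2(2^k)$ or
    $\Sym(2^k+1)$, and $[U,E_i]$ modulo the fixed points of $E_i$ is
    the natural irreducible module.
  \item\label{one} Suppose that no nontrivial characteristic subgroup
    of $Q$ is normal in $L$. Then $O^2(L)$ is a central product of
    $Q$-conjugate subgroups, each with exactly one noncentral
    $2$-chief factor. In particular, $L$ has exactly one noncentral
    chief factor in $R$.
  \end{enumthm}
\end{thm}
\begin{lem}\label{block}
  In the setting of Theorem~\ref{cgt}, put $J=J(Q)$, and suppose that
  no characteristic subgroup of $Q$ containing $\Omega\Z(Q)$ is normal
  in $L$. Then there are a $J$-invariant subgroup
  $K=O^2(K)\not\leq L_0$ of $L$ and a $KJ$-invariant elementary abelian
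  subgroup $V\leq J$ with the following properties, where
  $J_0=\C_J(V)$.
  \begin{enumthm}
  \item $[J_0,K]=V$.
  \item $KJ$ induces a group $\SL_2(q)$ on $V$, the module $V/\C_V(K)$
    is natural, and $\abs{J:J_0}=q$. If $q=2$, then $\abs{V}=4$.
  \item\label{torus} If $q>2$, there is $h\in\N_K(J)$ of odd order such
    that $\erz{h}$ is transitive on the nontrivial fixed points of $J$
    in $V/\C_V(K)$, and $K$ centralizes $\C_{\Omega\Z(Q)}(h)$.
  \end{enumthm}
\end{lem}
\begin{proof}
  If $Y\nteq L$ and $Y\cap Q\not\leq R$, then $\N_L(Y\cap Q)\leq L_0$.
  By the Frattini argument $Y\not\leq L_0$, so $YQ=L$ and
  $O^2(L)\leq Y$.

  Let $X$ be the largest characteristic subgroup of $Q$ that is normal
  in $L$. By hypothesis $\C_Q(X)\neq\C_R(X)$, so $O^2(L)$ centralizes
  $X$. Hence $\C_L(R/X)\leq R$, and \ref{cgt}\ref{one} applies to
  $L/X$. So $L$ has just one noncentral chief factor in $R$. It occurs
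  in $U$, since $\Omega\Z(Q)\leq U$ is not central. Consequently
  $[R,O^2(L)]\leq U$ and $\C_L(U)=R$.

  Now apply \ref{cgt}\ref{ff}, viewing $E$ as a subgroup of $L/R$. By
  the first paragraph, $E_1\not\leq L_0/R$. Choose $B\in\cA(Q)$ with
  nontrivial projection to $E_1$. If $E_1=\SL_2(q)$, put $\bar K=E_1'$.
  Otherwise $E_1=\Sym(n)$ with $n=2^k+1\geq5$, and we may assume that
  $(Q/R)\cap E_1$ fixes the point $n$ and is transitive on the others.
  An abelian subgroup of $E_1$ with orbit lengths $n_i$ has order at
  most $\prod n_i$, and its fixed space on the natural module has index
  $\prod2^{n_i-1}$. By~\eqref{off}, each member of $\cA(Q)$ thus
  projects onto a group generated by transpositions. Say $(1,2)$ occurs
  for $B$. Put $\bar K=\erz{(1,2,n)}$ and $q=2$.

  In both cases $J$ normalizes $\bar K$, and $\bar K$ generates $E_1$
  together with $(Q/R)\cap E_1$. Let $K$ be generated by the elements
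  of odd order in the preimage of $\bar K$, and put $V=[R,K]=[U,K]$.
  Then $K\not\leq L_0$, and $KJ$ acts on $V$ as stated. Since
  $\abs{V:\C_V(B)}\geq q\geq\abs{B:\C_B(V)}$, we get $V\leq J$ and
  $\abs{J:J_0}=q$ from~\eqref{off}. As $\bar K$ is faithful on $V$, we
  have $[J_0,K]\leq R$, and so $[J_0R,K]=[J_0R,K,K]=V$. This proves (i)
  and~(ii).

  For~\ref{torus}, let $h\in K$ have odd order and map to an element of
  order $q-1$ normalizing $(Q/R)\cap E_1$. It normalizes the preimage
  of $(Q/R)\cap E$, and hence $J$. The remaining assertions hold
  because $U=\C_U(E_1)V$ and $h$ acts as a generator of
  $\mathbb{F}_q^{\times}$ on the line fixed by $J$.
\end{proof}

The case $q=2$ will be settled, like~\ref{simple}\ref{sign}, by an odd
permutation.
\begin{lem}\label{four}
  Let $T$ be a normal $2$-subgroup of a group $\Gamma$, let $V\leq T$
  be a four-group, and put $R=\C_T(V)$. Suppose that $V\cap\Phi(R)=1$,
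  that $\N_\Gamma(R)=\N_\Gamma(V)$, and that $\Delta=\erz{V^\Gamma}$ is
  nonabelian. Then $V\not\leq\Gamma'$.
\end{lem}
\begin{proof}
  We have $R<T$, so $R$ has index $2$ in $P=\N_T(R)=\N_T(V)$. Write
  $[V,P]=\erz{z}$. For $W\in V^\Gamma$ define $R_W$ and $z_W$ likewise,
  and note that $R_W$ determines $W$. Let $E\nteq\Gamma$ be generated
  by all $z_W$. If $E\not\leq R$, then $\N_E(R)\not\leq R$, so
  $z\in[E,T]$ and $E=[E,T]$, which is absurd. Hence
  $W\cap\Z(\Delta)=\erz{z_W}$ for every $W$.

  Put $Y=\C_T(z)\geq\Delta P$ and $\cV=\{W\in V^\Gamma\mid z_W=z\}$.
  All $Y$-orbits on $\cV$ have length $\abs{Y:P}$. Counting four-groups
  as dihedral, we observe:
  \begin{itemize}
  \item[$(**)$] If $W,W_1\in\cV$ are distinct and $W_1$ lies in an
    $R_W$-invariant dihedral group $D\leq Y$, then $[W,W_1]\neq1$.
  \end{itemize}
  Otherwise $D\cap R_W=W_1$, since $z$ is not a square in $R_W$. Then
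  $[W_1,R_W]\leq\erz{z}\cap\Phi(R_W)=1$, so $R_W=R_{W_1}$ and $W=W_1$.

  Choose a chain $P=P_1<\dots<P_k=Y$ with indices $2$. We claim that
  $D_i=\erz{V^{P_i}}$ is dihedral of order $2^{i+1}$. Its $2^{i-1}$
  four-subgroups are then exactly the $P_i$-conjugates of $V$. Assume
  this for some $i<k$, and let $W=V^g$ with
  $g\in P_{i+1}\setminus P_i$. Then $W\not\leq D_i$, and
  $R_W\leq P_i$ normalizes $D_i$. The group $\C_{D_i}(W)$ contains no
  four-group by~$(**)$, and no element with square $z$. So $W$ is
  self-centralizing in $D_iW$, which is therefore dihedral or
  semidihedral~\cite[III.14.23, III.11.9]{hup}. Being generated by
  involutions, it is dihedral, of order $2^{i+2}$. In it $W$ has
  $2^{i-1}$ conjugates, which is its whole $P_i$-orbit. So
  $D_{i+1}=D_iW$, and the claim follows.

  Thus for each $W\in V^\Gamma$, the normal closure $D_W$ of $W$ in
  $\C_T(z_W)$ is dihedral. By~$(**)$, distinct members of $\cV$ never
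  commute. On the other hand, $D_W\nteq\Delta$ and
  $D_W\cap\Z(\Delta)=\erz{z_W}$. So for $W\notin\cV$ we have
  $D_V\cap D_W=1$ and $[V,W]=1$. In particular $\abs{\cV}\geq2$.

  Next, $\abs{\cV}$ is even. This is clear if $Y>P$. If $Y=P$, all
  members of $\cV$ are normal in $Y$. Three distinct members $V$,
  $\erz{z,w_1}$, $\erz{z,w_2}$ would give $w_1w_2\in R$ and
  $(w_1w_2)^2=z$, so $\abs{\cV}=2$ in this case.

  Finally, $\Gamma$ permutes the union of the sets
  $W\setminus\erz{z_W}$, for $W\in V^\Gamma$. An involution
  $v\in V\setminus\erz{z}$ moves exactly $2(\abs{\cV}-1)$ of these
  points. So $v$ is an odd permutation, and $v\notin\Gamma'$.
\end{proof}

\section{Fusion}
Let $N$ be a group and $T\in\syl_2(N)$. We use Alperin's fusion
theorem in the following form~\cite{alp,golC}: if $X,X^g\leq T$ with
$g\in N$, then conjugation by $g$ on $X$ is a composite of restrictions
of automorphisms induced by $\N_N(P)$ on subgroups $P$ with
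$\Z(T)\leq P\leq T$.

A subgroup $A\leq T$ is \emph{strongly closed} if $A^g\cap T\leq A$ for
all $g\in N$. If such an $A$ is abelian, then by Goldschmidt's
theorem~\cite[Theorem~A]{gol} every nonabelian composition factor of
$\erz{A^N}$ is $\mathrm{PSL}_2(2^n)$, $\mathrm{Sz}(2^n)$ or
$\mathrm{PSU}_3(2^n)$, or has an elementary abelian Sylow $2$-subgroup
of order $4$ or $8$.

\begin{proof}[Second proof of Theorem~\ref{main}]
  Let $G$ be a counterexample of least order. Its proper factor groups
  and proper supplements are solvable, so it has a nonabelian minimal
  normal subgroup $N$. Let $T\in\syl_2(N)$ and $\Gamma=\N_G(T)$. By the
  odd order theorem~\cite{ft}, $T\neq1$. If $1\neq X\leq T$ and
  $X\nteq\Gamma$, then $H=\N_G(X)$ is a proper supplement. So $H$ is
  solvable, has an anticentral element, and $H\cap N\leq H'$.

  Choose a minimal normal subgroup $A$ of $\N_G(J(T))$ inside $J(T)$,
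  and put
  \[ M=\N_G(A),\qquad Z=A\cap\Z(T). \]
  Then $1\neq Z\nteq\Gamma$, and Lemma~\ref{module} applies to the
  minimal normal subgroup $A$ of $M$. Call a subgroup $X\leq T$
  \emph{bad} if $\N_N(X)$ does not normalize $A\cap X$. We shall show
  that there are no bad subgroups.

  \begin{step}\label{s:inv}
    If $1\neq X\leq T$ and $X\nteq\Gamma$, then
    $\N_N(X)=O(\N_N(X))\N_{M\cap N}(X)$, and $X$ is not bad.
  \end{step}
  By \ref{module}\ref{inv} and~\ref{large}, Proposition~\ref{normal}
  applies to the images of $\N_G(X)$, $\N_N(X)$ and $A$ modulo
  $O(\N_N(X))$. The Frattini argument gives the factorization, whose
  first factor centralizes $X$.

  \begin{step}\label{s:test}
    Let $Z\leq P\leq T$ and $g\in\N_N(P)$. If $Z^g\leq A$, then $g$
    acts on $P$ like an element of $M\cap N$. Thus $g$ normalizes
    $A\cap P$ if and only if $Z^g\leq A$.
  \end{step}
  Both $J(T)$ and $J(T)^g$ centralize $Z^g$. By Sylow's theorem,
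  $J(T)^{gc}=J(T)$ for some $c\in\C_N(Z^g)$. So $gc\in M$ and
  $g\in\C_N(Z)(M\cap N)$. By Step~\ref{s:inv}, $g=um$ with
  $u\in O=O(\N_N(Z))$ and $m\in M\cap N$. Now $P$ and $P^u=P^{m^{-1}}$
  are Sylow subgroups of $PO\cap M=P(O\cap M)$. Adjusting $u$ and $m$
  by an element of $O\cap M$, we may assume $P^u=P$. Then
  $[P,u]\leq P\cap O=1$, as required.

  Suppose now that bad subgroups exist. Order the pairs
  $\mu(P)=(d(P),\abs{J(P)})$ lexicographically. If $P\leq P_1$, then
  $\mu(P)\leq\mu(P_1)$, with equality exactly when $J(P)=J(P_1)$. Let
  $\mu_0$ be the largest value of $\mu(\N_T(X))$ for bad $X$, and call
  a bad subgroup \emph{extremal} if it attains this value.

  \begin{step}\label{s:sylow}
    If $X$ is extremal, there is $g\in M\cap N$ with
    $\N_T(X)^g\leq\N_T(X^g)\in\syl_2(\N_N(X^g))$. The subgroup $X^g$ is
    again extremal.
  \end{step}
  First, no subgroup $P\geq Z$ of $T$ with $\mu(P)\geq\mu_0$ is bad.
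  Otherwise $J(P)\geq Z$ is bad by Step~\ref{s:test}, so
  $P_1=\N_T(J(P))$ satisfies $J(P_1)=J(P)$. Then $\N_T(P_1)=P_1$, so
  $P_1=T$ and $J(T)$ is bad, contrary to Step~\ref{s:inv}.

  Sylow's theorem provides a suitable $g\in N$. By Alperin's theorem,
  the preceding paragraph and Step~\ref{s:test}, $g$ acts on $\N_T(X)$
  like an element of $M\cap N$. Such an element maps $A\cap X$ onto
  $A\cap X^g$, so $X^g$ is bad.

  \begin{step}\label{s:block}
    Lemma~\ref{block} applies to a section $L$ of $N$.
  \end{step}
  Choose an extremal $Y$ with $Q=\N_T(Y)$ of largest order and, subject
  to this, with $Y$ of largest order. By Step~\ref{s:sylow},
  $Q\in\syl_2(\N_N(Y))$. The Frattini argument shows that $Y\C_Q(Y)$ is
  bad, so $Z\leq\C_Q(Y)\leq Y$. Hence $\C_N(Y)=\Z(Y)\times O$ with $O$
  of odd order. Identify $Q$ with its image in $\N_N(Y)/O$. In this
  group let $L\geq Q$ be minimal subject to not normalizing $A\cap Y$.
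  Then $\C_L(O_2(L))\leq O_2(L)$, and
  \[ L_0=\N_L(A\cap Y)=\{g\in L\mid Z^g\leq A\} \]
  is the only maximal subgroup of $L$ containing $Q$.

  An element of $L$ normalizing a subgroup $X\leq Q$ has a preimage in
  $\N_N(X)$, which acts on $X$ in the same way. So $X$ is bad whenever
  $Z\leq X\leq Q$ and $\N_L(X)\not\leq L_0$. If such an $X$ were
  characteristic in $Q$, the choice of $Y$ would force $Q=T$, contrary
  to Step~\ref{s:inv}. This verifies the hypotheses of
  Lemma~\ref{block}.

  Take $J$, $J_0$, $K$, $V$ and $q$ from that lemma, and put
  $P=\N_T(J_0)$. Since $\mu(J)=\mu_0$, we have
  \begin{equation}\label{sameJ}
    J(\N_T(X))=J\quad\text{for every bad $X$ normalized by $J$.}
  \end{equation}
  The subgroup $J_0$ contains $Z$ and is normalized by $K$. So it is
  extremal, and $J(P)=J$.

  \begin{step}
    $q=2$.
  \end{step}
  Let $q>2$. We first show $A\leq P$. If not, choose
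  $g\in\N_A(P)\setminus P$. This involution normalizes $J$. For
  $v\in V$, the element $[v,g]=g^vg$ lies in $A\cap J$ and commutes
  with $v$. If $v$ is not fixed by $J$ modulo $\C_V(K)$, then
  $\C_J(v)=J_0$. Such elements generate $V$, so
  $V^g\leq V(A\cap J_0)$ and $[V^g,J_0]\leq A\cap J_0'$. Conjugating by
  $g$, which centralizes $A$, we get $[V,J_0^g]\leq J_0'$. By the three
  subgroups lemma, $K$ centralizes $J_0'$. So $J_0^g\leq J$ acts
  trivially on $V/\C_V(K)$. Hence $J_0^g=J_0$, contrary to $g\notin P$.

  By \ref{module}\ref{large} we now have $A\leq\Z(J)\leq J_0$. Take $h$
  from \ref{block}\ref{torus}. Since $h\in\N_L(J)\leq L_0$, it acts on
  $J$ like an element of $M\cap N$, by Step~\ref{s:test}. The group
  $[A,h]\leq A\cap V$ meets $\C_V(K)$ trivially, so it embeds in the
  fixed space of $J$ on $V/\C_V(K)$. By \ref{module}\ref{singer},
  $[A,h]=1$. But then $K$ centralizes $Z$, contrary to $K\not\leq L_0$.

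  \begin{step}
    There are no bad subgroups.
  \end{step}
  We have $\abs{V}=4$ and $\abs{J:J_0}=2$, and some $x\in\N_N(J_0)$
  induces an automorphism of order $3$ with $[J_0,x]=V$ which does not
  normalize $A\cap J_0$. These facts, \eqref{sameJ} and $J(P)=J$
  survive conjugation as in Step~\ref{s:sylow}, and they imply
  $Z\leq J_0$. So we may assume that $P$ is a Sylow $2$-subgroup of
  $H=\N_N(J_0)$.

  Put $U=\Omega\Z(J_0)\geq VZ$, and choose $t\in B\setminus J_0$ for
  some $B\in\cA(J)$. By~\eqref{off}, $t$ is a transvection on $U$. The
  groups $[U,t^{x^i}]$, for $i=0,1,2$, are the three subgroups of order
  $2$ in $V$. A $2$-subgroup of $H$ contains at most one $G$-conjugate
  of $J$. So the product of any two $\N_G(J_0)$-conjugates of $t$ has
  odd order modulo $J_0$. Any such conjugate $t_1$ centralizes a
  hyperplane of $U$, hence some $[U,t^{x^i}]$. Then $t_1$ and $t^{x^i}$
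  generate a $2$-group on $U$, and so they agree on $U$. Thus the
  conjugates of $t$ induce a group $\Sigma\cong\Sym(3)$ on $U$, and
  $V=[U,\Sigma]$ is normal in $\N_G(J_0)$.

  Let $R=\C_P(V)$ and $H_1=\C_H(J_0/V)\nteq H$. Then $x\in H_1$, and
  $R$ is a Sylow subgroup of $\C_{H_1P}(V)$. By the Frattini argument,
  some $y\in\N_{H_1}(R)$ moves $[V,t]$. As $[R,t]\leq R\cap J=J_0$, the
  element $tt^y\in H_1$ centralizes $R/J_0$ and $J_0/V$. Its $2'$-part
  $w$ therefore satisfies $[R,w]=V$. So $R=V\times\C_R(w)$ and
  $V\cap\Phi(R)=1$. Both $w$ and $x$ have order $3$ on
  $U=V\times\C_U(\Sigma)$ and are trivial on the second factor. They
  thus generate the same group on $U$, and $Z^w\not\leq A$ by
  Step~\ref{s:test}. Hence every subgroup between $VZ$ and $R$ is bad.

  By~\eqref{sameJ} for $VZ$, the group $\N_T(V)$ normalizes $J$, and so
  $J_0$. Thus $R=\C_T(V)$. By~\eqref{sameJ} for $R$, the group
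  $\N_\Gamma(R)$ normalizes $J$, hence $R\cap J=J_0$, hence $V$.
  Finally, $\erz{V^\Gamma}$ is nonabelian, for otherwise
  $\erz{V^\Gamma}Z\leq R$ would be a bad normal subgroup of $\Gamma$.
  Lemma~\ref{four} gives $V\not\leq\Gamma'$. But
  $V\leq\Gamma\cap N\leq\Gamma'$, a contradiction.

  \begin{step}
    The final contradiction.
  \end{step}
  By Alperin's theorem, $A$ is strongly closed in $T$ with respect to
  $N$. So the simple factors $S_i$ of $N$ appear in Goldschmidt's list.
  Put $T_i=T\cap S_i$. In each case $\abs{\Omega\Z(T_i)}\geq4$, and
  $\N_{S_i}(T_i)$ contains an element $h_i$ of odd order permuting the
  involutions of $\Z(T_i)$ in a single cycle. In the three named
  families $h_i$ lies in a Cartan subgroup. For $T_i$ elementary
  abelian of order $4$ or $8$, it exists because $\N_{S_i}(T_i)$ fixes
  no involution of $T_i$, by transfer. Since $\Gamma$ is transitive on
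  the $S_i$, the group $\Omega\Z(T)$ is minimal normal in $\Gamma$.
  Now $h_1\in\Gamma'$ contradicts \ref{module}\ref{singer}.
\end{proof}

The plan of locating a block and then excluding it is borrowed from
the global $C(G,T)$ theorem of Aschbacher and others. Ordering local
subgroups by their Thompson subgroups goes back to Thompson; see
Henke~\cite{hen} for related arguments in fusion systems.

If $\alpha$ is a fixed-point-free automorphism of a group $K$, then
$\alpha^K=\alpha K$, so $\alpha$ is anticentral in $K\erz{\alpha}$. The
second proof thus shows without the classification that $K$ is
solvable. Rowley's proof of this~\cite{row} uses the classification.
The earlier proofs without it that we know of need extra hypotheses,
for instance on the order of $\alpha$~\cite{tho} or on the fixed points
of its powers~\cite{pet}.

\end{document}
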